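\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\om}{\omega}
\newcommand{\eps}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\AC}{\mathcal A}
\newcommand{\ff}{\mathfrak f}
\newcommand{\CZ}{\mu_{\scriptscriptstyle CZ}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\HF}{\operatorname{HF}}
\newcommand{\ind}{\operatorname{ind}}

\begin{document}

\title[Hamiltonian diffeomorphisms with one fixed point]{Hamiltonian diffeomorphisms with one fixed point, and the quantum limit}
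\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In dimension at least four, fixed points of a Hamiltonian diffeomorphism with equal actions and nearby indices can be merged by a smooth, Hofer-small perturbation. This gives smooth Hamiltonian diffeomorphisms with exactly one fixed point, for instance on $S^2\times\CP^2$ and on blow-ups of $\CP^2$, and with exactly two on $S^2\times S^2$. We compute the least number of fixed points for monotone products of Grassmannians, and for every closed symplectic manifold whose spheres of Chern number zero have dense areas.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M,\om)$ be a closed connected symplectic manifold of dimension $2n\geq4$. Two invariants of its spheres govern what follows. One is the minimal Chern number $N$, the positive generator of $c_1(\pi_2(M))$, with $N=\infty$ if this group is zero. The other is the group
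$$
\Gamma_0=\{\om(A)\mid A\in\pi_2(M),\ c_1(A)=0\}\subset\R .
$$
We write $\ff(M,\om)$ for the least number of fixed points of a smooth Hamiltonian diffeomorphism. The original, degenerate form of the Arnold conjecture \cite{ar} predicts that $\ff(M,\om)$ is at least the least number of critical points of a function on $M$, and hence at least $n+1$.

We compute $\ff(M,\om)$ for two large classes of manifolds, and the answer is often one. In the first class the minimum is attained arbitrarily close to the identity in Hofer's metric. It is therefore attained below the quantum limit of Kerman \cite{ke}, the supremum $\hbar$, over compatible $J$, of the least area of a nonconstant $J$-holomorphic sphere.

\subsection{Definitions}

A {\bf Hamiltonian} is a smooth function $H$ on $[0,1]\times M$. Its flow $\phi^t_H$ is determined by $\om(X_H,\cdot)=-dH_t$, and its {\bf length} is
$$
\|H\|=\int_0^1\big(\max H_t-\min H_t\big)\,dt .
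$$
The Hofer distance between two Hamiltonian diffeomorphisms is the infimum of the lengths of the paths joining them.

Let $x$ be a fixed point of $\phi^1_H$ whose orbit has a spanning disc $u$. Its action is
$$
\AC_H(x,u)=\int_0^1H_t(\phi^t_H(x))\,dt-\int u^*\om .
$$
If $x$ is nondegenerate, it also has a Conley--Zehnder index $\CZ(x,u)$. As in \cite{ke}, a critical point of a $C^2$-small Morse function, with the constant disc, has $\CZ=\ind-n$. Attaching a sphere $A$ to $u$ has the effect
\begin{equation}\label{recap}
(\AC_H,\ \CZ)\longmapsto\big(\AC_H-\om(A),\ \CZ-2c_1(A)\big).
\end{equation}
We regard $\phi^1_K\circ\phi^1_H$ as the endpoint of the concatenated path, which has length $\|H\|+\|K\|$. If $K$ vanishes near a fixed point of $\phi^1_H$, then the actions and indices of that point do not change.

\subsection{Results}

\begin{Theorem}\label{dense}
If $\Gamma_0$ is dense in $\R$, then
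\begin{equation}\label{formula}
\ff(M,\om)=\left\lceil\frac{\min\{N,n+1\}}{n-1}\right\rceil .
\end{equation}
For every $\eps>0$ this minimum is attained by some $\phi^1_H$ with $\|H\|<\eps$.
\end{Theorem}

So there is a map with a single fixed point exactly when $N<n$. For $N\geq n$ the minimum is two, unless $n=2$ and $N\geq3$, when it is three. The conclusion is typical, and it is not confined to irrational forms.

\begin{Corollary}\label{generic}
Suppose that spheres span a subspace of $H_2(M;\Q)$ of dimension at least three. Then \eqref{formula} holds on an open and dense set of symplectic forms on $M$.
\end{Corollary}

Monotone manifolds, for which $\Gamma_0=0$, can have equally few fixed points.

\begin{Theorem}\label{grass}
Let $M=\Gr(k_1,l_1)\times\dots\times\Gr(k_r,l_r)$ be a product of complex Grassmannians, of real dimension at least four, with the homogeneous K\"ahler form in the class $c_1$. Then
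$$
\ff(M,\om)=N=\gcd(l_1,\dots,l_r).
$$
\end{Theorem}

The degenerate Arnold conjecture is true for tori \cite{cz}, for $\CP^n$ \cite{for}, and when $\om$ and $c_1$ vanish on $\pi_2(M)$ \cite{fl,ho,ro}. For products of projective spaces Floer \cite{fl} obtained the weaker bound $N$, which was extended by Givental \cite{giv} and Schwarz \cite{sc}. Theorem \ref{grass} shows that this weaker bound is the true answer.

In the negative direction, Buhovsky, Humili\`ere and Seyfaddini \cite{bhs} constructed Hamiltonian \emph{homeomorphisms} with one fixed point in every dimension at least four. The nondegenerate conjecture, in its Morse number and stable Morse number forms, is disproved in the recent preprints \cite{o1,o2}. We understand that OpenAI has also given a smooth degenerate counterexample, with three fixed points on the quadric threefold where four are predicted, although we have not been able to consult that preprint. We know of no earlier smooth example with one fixed point, and of no earlier smooth counterexample in dimension four.

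For short Hamiltonians more was known. Schwarz \cite{sc} proved the cup-length estimate for rational forms when the length is sufficiently small. For arbitrary forms, Kerman \cite{ke} studied paths with $\|H\|<\hbar$ which are not length minimizing. He found at least $\operatorname{rk}H_*(M;\Z)$ orbits in a prescribed action window when $H$ is nondegenerate, and one such orbit in general. By Theorem \ref{dense}, a degenerate Hamiltonian need not have a second orbit, however short it is. The next result shows how common such examples are. A path is called regular if no $H_t$ is constant.

\begin{Theorem}\label{hofer}
Suppose that $M$ is simply connected, $\Gamma_0$ is dense and $N<n$. Then the Hamiltonian diffeomorphisms with exactly one fixed point are dense in Hofer's metric. No regular path from the identity to such a map minimizes length in its homotopy class.
\end{Theorem}

\subsection{Examples}

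\subsubsection{Monotone products}
Theorem \ref{grass} gives
$$
\ff(S^2\times S^2)=2,\qquad \ff(S^2\times\CP^2)=1,\qquad \ff(\Gr(k,l))=l .
$$
The Arnold conjecture predicts at least $3$, $4$ and $k(l-k)+1$ fixed points, respectively.

The first case shows the mechanism. Give both spheres area $2$ and rotate each by a half turn. With constant discs, the four fixed points have the following pairs $(\AC_H,\CZ)$:
$$
(1,2),\quad(0,0),\quad(0,0),\quad(-1,-2).
$$
Attaching one of the two spheres turns the first pair into the last. So the maximum can be merged with the minimum, and the two saddles with each other.

\subsubsection{Dense areas}
Blow up $\CP^2$ at two points, so that a line has area $1$ and the exceptional spheres have areas $e_1,e_2$. Then $N=1$, and $\Gamma_0$ is generated by $e_1-e_2$ and $1-3e_1$. If these numbers are rationally independent, then $\ff=1$. Likewise $\ff=1$ for a product of three spheres of generic areas. A simply connected Calabi--Yau manifold with $n\geq3$ has $\ff=2$ whenever its K\"ahler class is not a multiple of a rational class.

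\subsection{Fixed points with equal actions}

All of our examples come from the following result, whose proof uses no Floer theory.

\begin{Theorem}\label{merge}
Suppose that $\phi^1_H$ has finitely many fixed points. Let $x_1,\dots,x_m$ be distinct nondegenerate ones, with spanning discs $u_i$ such that
$$
\AC_H(x_1,u_1)=\dots=\AC_H(x_m,u_m)
$$
and such that, for some integer $\kappa$,
$$
|\CZ(x_i,u_i)-2\kappa|\leq n-1\qquad(i=1,\dots,m).
$$
For every $\eps>0$ there is a Hamiltonian $K$ with $\|K\|<\eps$, vanishing near the remaining fixed points, such that $\Fix(\phi^1_K\circ\phi^1_H)$ consists of these remaining points and exactly one other point.
\end{Theorem}

We join the $x_i$ by an arc, make the arc invariant without creating fixed points, put the map in a standard form near the arc, and collapse. The plan of creating an invariant tree and collapsing it comes from \cite{bhs}. There the fixed points have different actions, so the construction must pass to a $C^0$-limit. Here spheres absorb the differences of the actions, and every step is smooth. We also borrow Gromov's flexibility of curves \cite{gr}, Takens' idea of merging critical points on one level \cite{ta}, and a commutator trick of Eliashberg and Polterovich \cite{ep}, which Usher \cite{us} applied to submanifolds.

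\begin{Remark}
Theorem \ref{merge} does not move actions by large amounts. We therefore do not determine $\ff(M,\om)$ for a general manifold with discrete $\Gamma_0$.
\end{Remark}

\section{Modifications along arcs}\label{tools}

\subsection{Starting data}

In this section $\psi$ is a symplectomorphism of $M$ with finitely many fixed points. The following consequence of compactness is used several times.

\begin{description}
\item[($*$)] If $h$ is supported in a given compact set disjoint from $\Fix(\psi)$, and is sufficiently $C^0$-close to the identity, then $\Fix(h\psi)=\Fix(\psi)$.
\end{description}

On $\R^{2n}=\R\times\R\times\R^{2n-2}$ we use coordinates $(a,\alpha,w)$ and the form $d\alpha\wedge da+\om_0$. The {\bf axis} is the line $\{\alpha=0,\ w=0\}$. The maps
$$
D_\lambda(a,\alpha,w)=(a,\lambda^2\alpha,\lambda w),\qquad\lambda>0,
$$
fix the axis and multiply the symplectic form by $\lambda^2$.

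An {\bf arc} is a smooth embedding $c$ of a compact interval $J$ into $M$. By the isotropic neighborhood theorem, an arc has Darboux coordinates in which $c(a)=(a,0,0)$. They can be chosen smoothly in families, and so as to extend coordinates already given near finitely many disjoint subarcs.

Let $I$ be a finite union of disjoint compact intervals in the interior of $J$. A homotopy $v\colon[0,1]\times J\to M$ is {\bf supported in $I$} if $v(s,a)$ is independent of $s$ for $a$ outside a compact subset of the interior of $I$. It is {\bf balanced} if it has zero symplectic area over each component of $I$. It is an {\bf exact isotopy} if each $v(s,\cdot)$ is an arc and its restriction to each $[0,s]\times J$ is balanced.

The {\bf trace} of an isotopy $h_s$ of $M$ on $c$ is the homotopy $h_s(c(a))$. Two homotopies from $c$ to $c'$ are {\bf equivalent relative to} $J_0\subset J$ if they can be joined through homotopies from $c$ to $c'$ which are stationary on $J_0$.

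\subsection{Changing the linearization}

Let $\Sp^*$ be the set of matrices in $\Sp(2n)$ without the eigenvalue one. It has two components, distinguished by the sign of $\det(1-A)$. For the linearization at a fixed point this sign is $(-1)^{\CZ-n}$, see \cite{sz}.

\begin{Lemma}\label{linear}
Let the origin of a Darboux chart be a nondegenerate fixed point of $\psi$, and let $B$ lie in the same component of $\Sp^*$ as $d\psi(0)$. There is an arbitrarily short Hamiltonian isotopy $h_s$, supported arbitrarily near $0$, with the following properties. Its Hamiltonian and vector field vanish at $0$. For every $s$ we have $\Fix(h_s\psi)=\Fix(\psi)$, and $0$ is nondegenerate. Finally, $h_1\psi=B$ near $0$.
\end{Lemma}

\begin{proof}
Choose a path in $\Sp^*$ from $d\psi(0)$ to $B$, and $b>0$ with $|A^{-1}y-y|\geq2b|y|$ for all $A$ on the path. After subdividing the path, we may assume that $B=e^Xd\psi(0)$, where $X$ is as small as we like in terms of $b$.

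Write the germ $B\psi^{-1}$ as $e^Xg$, with $dg(0)=1$. The isotopy $g(sy)/s$ joins the identity to $g$, and its Hamiltonian is $O(|y|^3)$. Follow it by $e^{sX}$, and multiply the Hamiltonians by $\chi(y/\delta)$, where $\chi$ is a fixed cutoff function. The resulting isotopy $h_s$ has length $O(\delta^2)$, and $h_1=B\psi^{-1}$ near $0$. Its vector field is bounded by $(C|X|+O(\delta))|y|$, with $C$ depending only on $\chi$. For small $X$ and $\delta$ we get, on the support,
$$
|h_s(y)-y|\leq\tfrac b2|y|,\qquad|\psi^{-1}(y)-y|\geq b|y| .
$$
Hence $|h_s(y)-\psi^{-1}(y)|\geq\frac b2|y|$ there, which gives the claims about fixed points.
\end{proof}

\subsection{Hamiltonian isotopies of arcs}

The three lemmas of this subsection are standard forms of the flexibility of curves, compare \cite{gr,bhs,us}. All of them need $n\geq2$.

\begin{Lemma}\label{area}
Let $c_s$, $s\in[0,1]$, be a smooth family of arcs, $O\subset J$ an open interval, and $t(s)$ a smooth function. There are arcs $c_s'$, arbitrarily $C^0$-close to $c_s$ and equal to $c_s$ outside a compact subset of $O$, such that the short homotopy from $c_s$ to $c_s'$ has area $t(s)$. If $t$ vanishes near $s=0,1$, we can take $c'_s=c_s$ for $s=0,1$.
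\end{Lemma}

\begin{proof}
Use Darboux coordinates along $c_s$, and let $(q,p)$ be a conjugate pair among the coordinates $w$. For a nonzero bump function $\chi$ on $O$, let $c'_s$ be the graph over the axis given by
$$
q=\eta(s)\chi(a)\cos Ra,\qquad p=\zeta(s)\chi(a)\sin Ra,
$$
with the other normal coordinates zero. The area in question is $\pm\int p\,dq=C_R\,\eta(s)\zeta(s)$, where $|C_R|\to\infty$ as $R\to\infty$. Take $\eta$ small, equal to a constant $\eta_0>0$ on the support of $t$, and zero at $s=0,1$ if required. Then put $\zeta=t/(\eta_0C_R)$ with $R$ large.
\end{proof}

\begin{Lemma}\label{exact}
A balanced homotopy between two arcs, supported in $I$, can be $C^0$-approximated by an exact isotopy between them, supported in $I$.
\end{Lemma}

\begin{proof}
Make the homotopy stationary for $s$ near $0$ and $1$. Since $3<2n$, a generic small perturbation makes it a family of arcs. It remains balanced by Stokes' theorem. In each component of $I$ apply Lemma \ref{area}, with $t(s)$ the negative of the area swept out over that component up to time $s$.
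\end{proof}

\begin{Lemma}\label{short}
Let $v$ be a balanced homotopy from an arc $c$ to an arc $c'$, supported in $I$. Let $W$ be an open set containing $v([0,1]\times I)$. There is an arbitrarily short Hamiltonian isotopy $h_s$, generated by a Hamiltonian with compact support in $W$, such that $h_1\circ c=c'$. Its trace on $c$ is equivalent to $v$ relative to $c^{-1}(M\smallsetminus W)$.
\end{Lemma}

\begin{proof}
By Lemma \ref{exact} we may assume that $v$ is an exact isotopy. Put $D=v([0,1]\times I)$. Since $1+2<2n$, there is an arbitrarily short Hamiltonian isotopy $\theta_s$, supported in $W$, with $\theta_1(c(J))\cap D=\emptyset$.

Choose functions $G_s$ with $dG_s=-\om(\p_sv,\cdot)$ at the points of the arc $v(s,\cdot)$. By exactness we can take $G_s(v(s,a))=0$ for all $a\notin I$. So $G_s$ can be supported in a neighborhood of $D$ which lies in $W$ and misses $\theta_1(c(J))$. Its flow $f_s$ satisfies $f_s\circ c=v(s,\cdot)$, and fixes $\theta_1(c(J))$ pointwise. Set
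$$
h_s=f_1\theta_s^{-1}f_1^{-1}\theta_s .
$$
This path is at most twice as long as $\theta_s$. For every $r$ we have $f_r\theta_1^{-1}f_r^{-1}\theta_1\circ c=f_r\circ c$. In particular $h_1\circ c=c'$. The family $f_r\theta_s^{-1}f_r^{-1}\theta_s$ is the identity when $r=0$ or $s=0$, so it gives the required equivalence of traces.
\end{proof}

\subsection{Avoiding new fixed points}

The main step is to move the image of an arc under $\psi$ while keeping control of all fixed points, including those that might appear far from the arc.

\begin{Proposition}\label{move}
Let $\ell$ be an arc, and let $v$ be a balanced homotopy, supported in $I$, from $c=\psi\circ\ell$ to an arc $c'$. Assume that
$$
c(a),\,c'(a)\notin\Fix(\psi)\cup\{\ell(a)\}\qquad\text{for all }a\in I .
$$
Let $J_0$ be a compact subset of $J\smallsetminus I$. There is an arbitrarily short Hamiltonian isotopy $h_s$, generated by a Hamiltonian which vanishes near $\Fix(\psi)\cup c(J_0)$, such that
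$$
h_1\circ c=c'\qquad\text{and}\qquad\Fix(h_1\psi)=\Fix(\psi).
$$
Its trace on $c$ is equivalent to $v$ relative to $J_0$.
\end{Proposition}

\begin{proof}
Write $P_a=v([0,1]\times\{a\})$. By general position we may assume that
\begin{equation}\label{avoid}
P_a\cap\big(\Fix(\psi)\cup\{\ell(a)\}\big)=\emptyset\qquad\text{for all }a\in I .
\end{equation}
This condition is $C^0$-open. By Lemma \ref{exact} we may also assume that $v$ is an exact isotopy $c_s$.

\smallskip
\noindent{\bf Step 1. Reduction to disjoint paths.}
Let $I_0$ be a compact subset of the interior of $I$ outside which $v$ is stationary. Choose a function $\chi\geq0$, supported in the interior of $I$, which is positive on a compact neighborhood $I_1$ of $I_0$. Fix $s_0$. In Darboux coordinates along $c_{s_0}$ define
$$
c^\flat(a)=(a,0,\delta\chi(a)e),
$$
where $e$ is a unit vector and $\delta>0$ is small. For $s$ near $s_0$, let $v^s$ be the linear homotopy from $c_s$ to $c^\flat$.

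The paths of $v^{s_0}$ lie in distinct hyperplanes $\{a=\text{const}\}$, and $v^{s_0}$ embeds $[0,1]\times I_1$. The homotopy $v^s$ differs from $v^{s_0}$ only over $I_0$, by a $C^1$-small amount. So the paths of $v^s$ are pairwise disjoint as well. The form $\om$ vanishes on $v^{s_0}$ and $c_s$ is exact, so $v^s$ is balanced. It satisfies \eqref{avoid} if $\delta$ and $|s-s_0|$ are small.

By compactness of $[0,1]$, the homotopy $v$ is equivalent to a finite concatenation of such homotopies and their reverses. Condition \eqref{avoid} involves only $\ell$ and $\Fix(\psi)$, which will not change, so we can treat these homotopies in turn. From now on $v$ is balanced, satisfies \eqref{avoid}, and has pairwise disjoint paths $P_a$, $a\in J$.

\smallskip
\noindent{\bf Step 2. Each path can be displaced.}
We perturb $\psi$ so that
\begin{equation}\label{displace}
\psi(P_a)\cap P_a=\emptyset\qquad\text{for all }a\in I .
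\end{equation}
Suppose that $z$ and $\psi(z)$ both lie in $P_a$, with $a\in I$. If $\psi(z)=c(b)$ for some $b\in J$, then $P_b$ meets $P_a$. This forces $b=a$ and $z=\ell(a)$, contrary to \eqref{avoid}. So all such points $\psi(z)$ form a compact set disjoint from $c(J)\cup\Fix(\psi)$.

Replace $\psi$ by $\theta\psi$, where $\theta$ is a generic $C^\infty$-small Hamiltonian diffeomorphism supported near this compact set. The equation $\theta\psi(v(s,a))=v(s',a)$ imposes $2n\geq4$ conditions on three unknowns. By parametric transversality it has no solutions with $a\in I$. The arc $\psi\circ\ell$ is unchanged, and so is the fixed point set, by ($*$).

\smallskip
\noindent{\bf Step 3. Moving in two layers.}
Cover each component of $I$ by a chain of short compact subintervals $L_j$. Consecutive intervals overlap in an interval with nonempty interior, and all other pairs are disjoint. By \eqref{displace} and the disjointness of the paths, if the $L_j$ are short enough then the sets $v([0,1]\times L_j)$ have open neighborhoods $W_j$ such that:
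\begin{itemize}
\item $W_j$ is disjoint from $\Fix(\psi)\cup c(J_0)$;
\item $W_j\cap W_k=\emptyset$ unless $L_j$ and $L_k$ are equal or consecutive;
\item $\psi(W_j)\cap W_k=\emptyset$ if $L_j$ and $L_k$ are equal or consecutive.
\end{itemize}

Choose a smooth function $\beta\colon J\to[0,1]$ which, away from the overlaps, is one on the even intervals and zero on the odd ones. It should change between these values on $I$ only within the interiors of the overlaps. Put $c^*(a)=v(\beta(a),a)$. After a small perturbation inside the overlaps, $c^*$ is an arc. Then $v$ is equivalent to a homotopy $v^-$ from $c$ to $c^*$, supported in the even intervals, followed by a homotopy $v^+$ from $c^*$ to $c'$, supported in the odd intervals. Over $L_j$ the relevant homotopy stays in $W_j$. Let $A_j$ be its area.

The $A_j$ belonging to one component of $I$ add up to zero. Applying Lemma \ref{area} to $c^*$ inside $L_j\cap L_{j+1}$ changes $A_j$ and $A_{j+1}$ by arbitrary opposite amounts. Working from left to right, we make every $A_j$ zero.

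Lemma \ref{short} now gives short isotopies $h^-$ and $h^+$ which realize $v^-$ and $v^+$. The first is supported in the disjoint union of the even $W_j$, and the second in the disjoint union of the odd $W_j$. Let $h=h^+_1h^-_1$. If $h(y)\neq y$, then $y\in W_j$ and $h(y)\in W_k$ for equal or consecutive intervals $L_j,L_k$.

Suppose that $h\psi(z)=z$ and $\psi(z)\neq z$. Taking $y=\psi(z)$ gives $\psi(z)\in W_j\cap\psi(W_k)$, which is empty. So $h\psi$ has no new fixed points. The old ones lie outside the support of $h$.
\end{proof}

\subsection{Germs along an arc}

\begin{Lemma}\label{germ}
Let $g$ be a symplectic embedding of a neighborhood of a segment $J$ of the axis into $\R^{2n}$, which fixes $J$ pointwise. Assume that $g$ is the identity near the points of $J$ outside the interior of $I$. Assume also that over each component of $I$ the loop $a\mapsto dg(a,0,0)$ is contractible in $\Sp(2n)$. Then $g$ agrees near $J$ with the endpoint of a Hamiltonian isotopy which is arbitrarily short, arbitrarily $C^0$-small, and supported arbitrarily near $I$.
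\end{Lemma}

\begin{proof}
Along the axis, $dg$ fixes $\p_a$ and hence preserves $d\alpha$. So the $\alpha$-component of $g$ has no term linear in $w$. It follows that $g_\lambda=D_\lambda^{-1}gD_\lambda$ extends smoothly to $\lambda=0$, with
$$
g_0(a,\alpha,w)=\big(a,\ \alpha+q_a(w),\ L(a)w\big).
$$
Here $L(a)\in\Sp(2n-2)$, and $q_a$ is a quadratic form. For any path $L$ there is exactly one choice of $q_a$ making this map symplectic, namely $q_a(w)=\pm\frac12\om_0(L'(a)w,L(a)w)$ with a fixed sign.

Along the axis $dg_0=1\oplus L$, and the inclusion $\Sp(2n-2)\to\Sp(2n)$ is an isomorphism on $\pi_1$. So $L$ is a contractible loop over each component of $I$. Contracting these loops, and then using $g_\lambda$, we join the identity to $g$ through symplectic germs which fix $J$ pointwise and are the identity near its points outside the interior of $I$.

This isotopy is generated by Hamiltonians which are $O(|(\alpha,w)|^2)$ and vanish near those points. Cut them off at distance $\delta$ from the axis. The new Hamiltonians are $O(\delta^2)$, their vector fields are $O(\delta)$, and the flow is unchanged near $J$.
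\end{proof}

\subsection{The model and its collapse}\label{model}

Let $m\geq2$, and let $d_1,\dots,d_m$ be integers between $1$ and $2n-1$. Choose a smooth function $\sigma$ on $\R$ with zeros exactly at $1,\dots,m$, and a smooth family of quadratic forms $Q_a$ on $\R^{2n-2}$. We require $Q_i$ to be nondegenerate of index $d_i-1$, and
$$
\sigma(a)=(-1)^i(a-i),\qquad Q_a=Q_i
$$
for $a$ near $i$. For $i=1$ and $i=m$ these formulas should hold near all of $(-\infty,1]$ and $[m,\infty)$, respectively. Set
$$
F(a,\alpha,w)=\sigma(a)\alpha+Q_a(w).
$$
The critical points of $F$ are the points $p_i=(i,0,0)$, and $p_i$ has Morse index $d_i$. Since $F\circ D_\lambda=\lambda^2F$, the flow of $F$ commutes with $D_\lambda$. On the axis it is the flow of $\dot a=\sigma(a)$.

\begin{Lemma}\label{collapse}
There is a smooth function $F'$ with exactly one critical point $o$, which equals $F$ outside a compact subset $B$ of the slab $\{0<a<m+1\}$.
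\end{Lemma}

\begin{proof}
Let $\Sigma$ be the segment $[1,m]$ of the axis. Choose a smooth convex function $\varrho\geq0$ which vanishes exactly on $[1,m]$ and exceeds one at $0$ and $m+1$. Put $R=\varrho(a)+\alpha^2+|w|^2$, $B=\{R\leq1\}$ and $S=\p B$.

Let $b\colon\R\to[0,\frac12]$ be smooth and vanish exactly on $[1,m]$. Let $\bar a$ be the point of $[1,m]$ nearest to $a$. The vector field
$$
Z=b(a)(a-\bar a)\p_a+(1-b(a))\alpha\p_\alpha+\tfrac12w\p_w
$$
is smooth. It satisfies $ZF=F$, and $ZR>0$ off $\Sigma$. The radial field $E$ centered at $o=p_1$ also satisfies $ER>0$ off $\Sigma$. Let $Y$ be a convex combination of the two which equals $E$ on $\{R\leq\frac14\}$ and $Z$ on $\{R\geq\frac12\}$. Its flow identifies $S\times(-\infty,0]$ with $B\smallsetminus\{o\}$. In these coordinates $(\xi,t)$ we have $F=e^tF(\xi)$ for $t$ near zero.

Choose a positive function $\rho$ with $\rho'>0$, equal to $e^t$ near $t=0$ and to $\exp(-e^{-t})$ for $t\ll0$. Define $F'=\rho(t)F(\xi)$ on $B\smallsetminus\{o\}$, $F'(o)=0$, and $F'=F$ outside $B$. Near $o$, the point $\xi$ and the difference $t-\log|z-o|$ are smooth functions of the direction of $z-o$. So $F'$ is smooth and flat at $o$.

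At any other critical point in $B$ we would have $F(\xi)=0$ and $d(F|_S)(\xi)=0$. Since $ZF=F$ and $Z$ is transverse to $S$, the point $\xi$ would be critical for $F$. But the critical points of $F$ lie in $\Sigma$.
\end{proof}

Fix a compact neighborhood $B'$ of $B$ in the slab. Let $\Phi$, $\Phi'$ and $\tau$ be the time $T$ maps of the flows of $F$, $F'$ and $\sigma$. We choose $T>0$ once and for all, so small that the following hold.
\begin{description}
\item[M1] Each $p_i$ is a nondegenerate fixed point of $\Phi$ with index $\CZ=d_i-n$, and $\tau([0,m+1])\subset(-1,m+2)$.
\item[M2] The map $\Phi'\Phi^{-1}$ is generated by a Hamiltonian supported in $B'$.
\item[M3] The only fixed point of $\Phi'$ in $B'$ is $o$.
\end{description}
The last condition can be met because nonconstant periodic orbits through a compact set have periods bounded away from zero \cite{yo}.

\section{Proof of Theorem \ref{dense}}\label{pfdense}

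In this section and the next two we assume Theorem \ref{merge}, whose proof is in Section \ref{pfmerge}. Let $\nu$ be the right side of \eqref{formula}.

\subsection{The upper bound}

Consider the $\nu$ windows
$$
\{\mu\in\Z\mid|\mu-2\kappa_j|\leq n-1\},\qquad\kappa_j=j(n-1)-1,\quad0\leq j<\nu .
$$
Their union consists of the integers from $-n-1$ to $-n-1+2\nu(n-1)$. If $\nu(n-1)\geq n+1$, it contains all integers from $-n$ to $n$. If $\nu(n-1)\geq N$, it contains all residues modulo $2N$. One of these two inequalities holds.

Let $f$ be a $C^2$-small Morse function with $\|f\|<\eps/2$. For each critical point $x$, choose a function $\beta_x$ equal to one near $x$ and to zero near the other critical points. There is an $\eta>0$ such that, whenever all $|t_x|<\eta$, the function
$$
H=f+\sum_xt_x\beta_x
$$
is $C^2$-small, has the same critical points as $f$, and has $\|H\|<\eps/2$. These critical points are then the only fixed points of $\phi^1_H$.

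For each $x$ choose a sphere $A_x$ such that $\ind(x)-n-2c_1(A_x)$ lies in one of the windows. Since $\Gamma_0$ is dense, we can add to $A_x$ a sphere of Chern number zero so that $t_x=\om(A_x)-f(x)$ satisfies $|t_x|<\eta$. Use $A_x$ as the spanning disc of $x$. By \eqref{recap}, all the fixed points then have action zero. They fall into at most $\nu$ groups, each with indices in one window.

Apply Theorem \ref{merge} to each group in turn. Each application leaves the other groups, with their actions and indices, untouched. The result has length less than $\eps$ and at most $\nu$ fixed points.

\subsection{The lower bound}

Here the density of $\Gamma_0$ is not needed. There is always one fixed point \cite{fo,lt}, so assume that $\nu\geq2$. Then $N\geq n$, and $M$ is weakly monotone. We use Floer homology over the rational Novikov ring, with the integer grading by $\CZ$. The group $\HF_j$ contains $H_{j+n}(M;\Q)$, see \cite{hs,pss}. It is therefore nonzero for $j=-n,-n+2,\dots,n$. These degrees represent $\min\{N,n+1\}$ different residues modulo $2N$.

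Suppose that $\phi^1_H$ has finitely many fixed points. If $\HF_j\neq0$, then the local Floer homology $\HF^{loc}_j(x,u)$ is nonzero for some $(x,u)$. Indeed, for a small nondegenerate perturbation, the Floer differential is the sum of the local differentials and of terms which lower the action by a definite amount. If all local groups vanished in degree $j$, we could repeatedly lower the action of a cycle of degree $j$ by a definite amount by subtracting boundaries. The cycle would then bound in the completed complex.

Changing $u$ shifts degrees by a multiple of $2N$. So it suffices to show that $\HF^{loc}_*(x,u)$ is nonzero in at most $n-1$ degrees congruent to $n$ modulo two.

Let $2e$ be the algebraic multiplicity of the eigenvalue one of $d\phi^1_H(x)$. Up to a shift, $\HF^{loc}_*(x,u)$ is the local Morse homology of an isolated critical point of a function on $\R^{2e}$. If $e=n$, then Morse degree $d$ corresponds to Floer degree $d-n$ plus an even number. See \cite{gi,gg2} for these facts.

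The local Morse homology of a local extremum is concentrated in one degree. In all other cases it lies in degrees $1,\dots,2e-1$. If $e<n$, at most $n-1$ of these degrees have a given parity. If $e=n$, the relevant degrees are $2,4,\dots,2n-2$, and again there are $n-1$ of them. This proves Theorem \ref{dense}.

\begin{proof}[Proof of Corollary \ref{generic}]
The classes of spheres with $c_1=0$ have rank at least two in homology. So the forms with dense $\Gamma_0$ are dense among all symplectic forms. Given such a form, choose $f$, $\eta$ and the spheres $A_x$ as above. The same choices work for all nearby forms, because the conditions $|\om(A_x)-f(x)|<\eta$ are open and $c_1$ does not change. The lower bound holds for every form.
\end{proof}

\section{Proof of Theorem \ref{grass}}

On $\Gr(k,l)$, where a line has area $l$, consider the function
$$
H(V)=\operatorname{tr}\big(\operatorname{diag}(0,1,\dots,l-1)\,\Pi_V\big),
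$$
where $\Pi_V$ is the orthogonal projection onto $V$. In time one its flow rotates the $j$th coordinate of $\mathbb C^l$ through $j/l$ of a turn. The fixed points are the coordinate subspaces $V_S$, for $S\subset\{0,\dots,l-1\}$ with $k$ elements. At $V_S$ every weight space turns by a nonzero angle smaller than a full turn. So $V_S$ is nondegenerate, and with the constant disc $\CZ(V_S)=\ind(V_S)-k(l-k)$. Moreover,
$$
\ind(V_S)=2\,\#\{(i,j)\mid i\in S,\ j\notin S,\ j<i\}=2\big(H(V_S)-\min H\big).
$$

On the product take the sum of these functions, normalized to have minimum zero. All actions are integers, and
$$
\CZ=2\AC_H-n .
$$
Since $[\om]=c_1$, this identity holds for every spanning disc, by \eqref{recap}. Fixed points whose actions agree modulo $N$ therefore have discs with equal actions and equal indices. As $n\geq2$, any single index satisfies the hypothesis of Theorem \ref{merge}. Merging each residue class leaves at most $N$ fixed points.

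The reverse inequality is the quantum cup-length argument of \cite{fl,sc}, which we recall. Let $H$ be any Hamiltonian with $r<\infty$ fixed points. Let $y$ be the divisor class of the first factor. By the quantum Pieri rule \cite{be}, all its quantum powers $y^j$ are nonzero.

When the fixed points are isolated, quantum multiplication by a class of positive codimension strictly lowers spectral invariants \cite{sc,gg1}. So the numbers $c(y^j,H)$ are distinct. They lie in the action spectrum, a union of at most $r$ cosets of $N\Z$. For degree reasons every term of $y^j$ has area between $j-n$ and $j$, so $c(y^j,H)=-j+O(1)$. Counting the values with $j\leq j_0$ gives $j_0\leq rj_0/N+O(1)$. Hence $r\geq N$.

\section{Proof of Theorem \ref{hofer}}

Nondegenerate maps are dense, so let $\phi^1_H$ be nondegenerate. All its orbits are contractible. Since $N<n$, the integers $\mu$ with $|\mu|\leq n-1$ represent every residue modulo $2N$. So each fixed point has a spanning disc with index in this range. Since $\Gamma_0$ is dense, the disc can also be chosen with action arbitrarily close to zero.

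Choose functions $\beta_x$ as in Section \ref{pfdense}, and compose with the time one map of $\sum t_x\beta_x$. For small $t_x$ this adds $t_x$ to the action of $x$ and, by ($*$), creates no fixed points. We can thus make all the actions zero. Theorem \ref{merge} then gives a Hofer-close map with one fixed point.

A regular path which minimizes length in its homotopy class has a fixed global maximum and a fixed global minimum \cite{bp,lm}. These are two different fixed points of its endpoint. This proves the second assertion.

\section{Proof of Theorem \ref{merge}}\label{pfmerge}

We may assume that $m\geq2$. Put $\mu_i=\CZ(x_i,u_i)$, and use the model of Section \ref{model} with
$$
d_i=\mu_i-2\kappa+n\in\{1,\dots,2n-1\}.
$$
Starting from $\psi=\phi^1_H$, we modify $\psi$ four times. After each modification we write $\psi$ for the new map and $H$ for the concatenated Hamiltonian. Each modification is arbitrarily short, and its Hamiltonian vanishes near the fixed points other than $x_1,\dots,x_m$.

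\subsection{Near the fixed points}

Choose a Darboux chart at $x_i$ which identifies $x_i$ with $p_i$. By {\bf M1}, the index of $p_i$ is $\mu_i-2\kappa$, which has the parity of $\mu_i$. So $d\psi(x_i)$ and $d\Phi(p_i)$ lie in the same component of $\Sp^*$. The map $\Phi$ is linear near $p_i$, so Lemma \ref{linear} lets us arrange that $\psi=\Phi$ near each $x_i$. The actions do not change, because the Hamiltonians vanish at the $x_i$. The indices do not change, because the $x_i$ stay nondegenerate.

The linear map $d\Phi(p_1)$ commutes with the symplectic maps
$$
(a-1,\alpha,w)\mapsto(\lambda(a-1),\alpha/\lambda,w).
$$
Composing the chart at $x_1$ with such a map, we may assume that it contains the segment $[-1,1]$ of the axis, and that $\psi=\Phi$ near $[0,1]$. In the same way, the chart at $x_m$ contains $[m,m+2]$, and $\psi=\Phi$ near $[m,m+1]$.

Extend these pieces of the axis to an arc $\ell\colon[-1,m+2]\to M$ with $\ell(i)=x_i$, which contains no other fixed point. Extend the charts to Darboux coordinates along $\ell$. Put
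$$
J=[0,m+1],\qquad J_0=[0,1]\cup\{2,\dots,m-1\}\cup[m,m+1].
$$

\subsection{Making the arc invariant}

Consider the arcs $c=\psi\circ\ell$ and $c'=\ell\circ\tau$ on $J$. They agree near $J_0$. Choose compact intervals $I_i\subset(i,i+1)$, for $1\leq i<m$, whose interiors contain the closure of the set where $c$ and $c'$ differ. Let $I$ be their union.

Over $[i,i+1]$, the trajectories of $H$ show that $c$ is homotopic, with fixed endpoints, to $\ell$ preceded by the reversed orbit of $x_i$ and followed by the orbit of $x_{i+1}$. These orbits are contractible. So there is a homotopy $v$ from $c$ to $c'$ supported in $I$.

For $a\in[1,m]$ form a loop $\gamma_a$ as follows. Follow the trajectory of $H$ from $\ell(a)$ to $c(a)$, then follow $v(\cdot,a)$ to $\ell(\tau(a))$, and then return to $\ell(a)$ along $\ell$. The loop $\gamma_i$ is the orbit of $x_i$. The loops with $a\in[i,i+1]$ sweep out a cylinder $C_i$. By adding spheres to $v$, we arrange that the sphere formed by $u_i$, $C_i$ and the reversed disc $u_{i+1}$ is null-homologous for each $i$.

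Since $\om(\cdot,X_H)=dH_t$, the part of $C_i$ swept out by trajectories has area
$$
\int_0^1\Big(H_t(\phi^t_H(x_{i+1}))-H_t(\phi^t_H(x_i))\Big)\,dt .
$$
The part which lies in $\ell$ has zero area. Hence the area of $v$ over $I_i$ equals, up to sign,
$$
\AC_H(x_{i+1},u_{i+1})-\AC_H(x_i,u_i)=0 .
$$
So $v$ is balanced.

For $a\in I$, the points $\ell(a)$ and $\ell(\tau(a))$ are distinct, and neither is fixed by $\psi$. Proposition \ref{move} therefore applies. After this modification the fixed points are the same, $\psi=\Phi$ near $\ell(J_0)$, and
$$
\psi\circ\ell=\ell\circ\tau\quad\text{on }J .
$$
The trace of the modification is equivalent to $v$. So we may now take $\gamma_a$ to be the trajectory of $\ell(a)$, closed up along $\ell$, without changing the homotopy classes of the cylinders $C_i$.

\subsection{Matching the model along the arc}

Trivialize $TM$ symplectically over the family of loops $\gamma_a$. We choose the trivialization to be the coordinate frame along the closing segments in $\ell$, and to extend over $u_1$. By the choice of the $C_i$, it then extends over every $u_i$.

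In this trivialization, the linearized flow of $H$ lifts the path $a\mapsto d\psi(\ell(a))$ to the universal cover of $\Sp(2n)$. At $a=i$ the lift has index $\mu_i$. Similarly, the linearized flow of $F$ lifts the path $a\mapsto d\Phi(a,0,0)$. At $a=i$ this lift has index $\mu_i-2\kappa$.

At $a=i$ the two matrices are equal. Two lifts of one matrix in $\Sp^*$ differ by a deck transformation which is determined by the difference of their indices. That difference is $2\kappa$ for every $i$. Hence the loop
$$
a\longmapsto d\Phi(a,0,0)\,d\psi(\ell(a))^{-1},\qquad a\in[i,i+1],
$$
lifts to a closed loop, and is contractible.

The germ $g=\Phi\psi^{-1}$ along the segment $\tau(J)$ thus satisfies the hypotheses of Lemma \ref{germ}. The isotopy given by that lemma is $C^0$-small, and is supported near a compact part of $\ell$ which contains no fixed points. By ($*$), composing with it does not change the fixed point set. We now have $\psi=\Phi$ on a neighborhood $U$ of $\ell(J)$.

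\subsection{Collapsing the arc}

For small $\lambda$ the set $D_\lambda(B')$ lies in $U$, and the only fixed points of $\psi$ in it are $x_1,\dots,x_m$. By {\bf M2}, the map
$$
g_\lambda=D_\lambda\,\Phi'\Phi^{-1}D_\lambda^{-1}
$$
is generated by a Hamiltonian supported in $D_\lambda(B')$, of length $O(\lambda^2)$. Extend it to $M$ by the identity.

Outside $D_\lambda(B')$, the maps $g_\lambda\psi$ and $\psi$ have the same fixed points. On $D_\lambda(B')$ we have, because $\Phi$ commutes with $D_\lambda$,
$$
g_\lambda\psi=D_\lambda\Phi'D_\lambda^{-1}.
$$
By {\bf M3} this map has exactly one fixed point there. The concatenation of the four modifications is the required Hamiltonian $K$. \qed

\end{document}
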